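\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\GG{{\mathcal G}}
\def\VV{{\mathcal V}}
\def\LL{{\mathcal L}}
\def\FF{{\mathcal F}}
\def\DD{{\mathcal D}}
\def\bW{{\mathbf W}}
\def\bE{{\mathbf E}}
\def\sL{{\mathsf L}}
\def\ot{\otimes}
\def\eps{\varepsilon}
\def\oA{\mathring A}
\def\Sym{\operatorname{Sym}}
\def\Int{{\textstyle\int}}

\title[Rational models for configuration spaces]
{Rational models for configuration spaces of topological manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

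\begin{abstract}
P.~Lambrechts and D.~Stanley built a dg-algebra $E_n(A)$ from a Poincar\'e
duality model $A$ of a simply connected closed manifold $M$, and conjectured
that it is a rational model for the space of $n$-configurations of $M$.
N.~Idrissi proved the real version, for smooth $M$.

We prove the conjecture over the rationals, without assuming that $M$ is
smooth. In dimension at least $4$ it is enough that $M$ be orientable with
$b_1(M)=0$, and an example shows that the last condition cannot be dropped.
We also obtain rational models for configuration spaces of punctured
manifolds. They extend the complex models found by B.~Berceanu, M.~Markl and
\c S.~Papadima for simply connected algebraic varieties.
\end{abstract}

\maketitle

\section{\bf Introduction and the main results}
\label{intro}

For a manifold $M$ and a finite set $S$, let $F(M,S)\subset M^S$ be the space
of injective maps $S\to M$, and put $F(M,n):=F(M,\{1,\dots,n\})$. A
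long-standing problem asks whether the rational homotopy type of a simply
connected closed manifold $M$ determines that of $F(M,n)$;
see~\cite[\S39, Problem~8]{FHT}.

For a smooth compact complex algebraic variety, Fulton--MacPherson~\cite{FM}
and K\v r\'\i\v z~\cite{Kriz} wrote down a model of $F(M,n)$ in cohomological
terms. Berceanu, Markl and Papadima~\cite{BMP} made this model smaller. They
also derived from it a model, with complex coefficients, for the configuration
spaces of a simply connected variety with one point removed. Rational models
for general complements of smooth arrangements in compact varieties were later
given by Zakharov~\cite{Zak}. All these topological results rest on Hodge
theory. Lambrechts and Stanley~\cite{LS2} proposed an extension of the
K\v r\'\i\v z model to arbitrary simply connected closed manifolds, which we
now recall.

By a DGA we mean a $\Z$-graded commutative differential algebra over $\Q$. We
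write $\Omega(X)$ for Sullivan's polynomial forms on the singular simplices of
$X$. A {\em rational model\/} of $X$ is a DGA joined to $\Omega(X)$ by a chain
of quasi-isomorphisms. Sullivan algebras are cofibrant among $\Z$-graded
DGA's~\cite{Hin}, so allowing negative degrees does not change this notion for
connected algebras.

Let $M$ be a closed connected orientable $m$-manifold. A {\em Poincar\'e
duality model\/} of $M$ is a finite-dimensional, non-negatively graded rational
model $A$ with $A^0=\Q$, endowed with a linear form $\int:A^m\to\Q$ which kills
boundaries and makes the pairing $\int ab$ perfect. Such models exist when
$H^1(M;\Q)=0$, by~\cite{LS1}. The {\em diagonal class\/} is the unique element
$\Delta\in(A\ot A)^m$ such that
\begin{equation}
\label{diag}
(a\ot1)\Delta=(1\ot a)\Delta\ \mbox{ for all $a\in A$},\qquad
(\Int\ot1)\Delta=1 .
\end{equation}
It is a cocycle, and it is {\em symmetric\/} in the sense that the graded flip
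multiplies it by $(-1)^m$. Subscripts will indicate the tensor factors in which
an element is placed.

\begin{definition}
\label{def:E}
Let $A$ be a DGA and let $\nabla\in(A\ot A)^m$ be a symmetric cocycle with
$(a\ot1)\nabla=(1\ot a)\nabla$ for all $a$. The DGA $E_S(A,\nabla)$ is
generated over $A^{\ot S}$ by elements $G_{ij}=(-1)^mG_{ji}$ of degree $m-1$,
for $i\ne j$ in $S$, subject to
\begin{equation}
\label{arnold}
G_{ij}^2=0,\qquad G_{ik}G_{jk}=G_{ij}(G_{jk}-G_{ik}),\qquad
a_iG_{ij}=a_jG_{ij},
\end{equation}
with $dG_{ij}=\nabla_{ij}$. For a Poincar\'e duality model we put
$E_S(A):=E_S(A,\Delta)$.
\end{definition}

The {\em Lambrechts--Stanley conjecture\/} says that $E_n(A)$ is a rational
model of $F(M,n)$ when $M$ and $A$ are simply connected. The two main known
cases are the following.

\begin{theorem}[K\v r\'\i\v z~\cite{Kriz}, Idrissi~\cite{I1}]
\label{known}
If $M$ is a smooth complex projective variety, then $E_n(H^*(M;\Q))$ is a
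rational model of $F(M,n)$. If $M$ is a simply connected closed smooth
manifold, then $E_n(A)\ot\R$ is a real model of $F(M,n)$.
\end{theorem}

Real homotopy invariance was proved independently by Campos and
Willwacher~\cite{CW}, and real models for smooth manifolds with boundary are
constructed in~\cite{CILW}. These proofs use configuration space integrals,
which need both a smooth structure and real coefficients. Over $\Q$, the case
$n=2$ is settled when $M$ is $2$-connected~\cite{LS0} or of even
dimension~\cite{CB}, and Willwacher~\cite{W2} obtained rational graph models for
parallelized smooth manifolds. Recent accounts of the problem, with new
integral and $\ell$-adic results, are given in~\cite{I2} and~\cite{CH}.

Both $E_S(A)$ and $\Omega(F(M,S))$ are functors on the category of finite sets
and injections. We call such functors {\em FI-DGA's\/}. Two of them are
{\em weakly equivalent\/} if they are joined by a chain of natural
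quasi-isomorphisms. Our main result, proved in Section~\ref{sec:punct}, is the
following.

\begin{theorem}
\label{main}
Let $M$ be a closed connected orientable topological manifold of dimension
$m\ge4$ with $H^1(M;\Q)=0$, and let $A$ be any Poincar\'e duality model of $M$.
Then the FI-DGA's $S\mapsto E_S(A)$ and $S\mapsto\Omega(F(M,S))$ are weakly
equivalent. In particular, $E_n(A)$ is a $\Sigma_n$-equivariant rational model
of $F(M,n)$, for every $n$.
\end{theorem}

In dimensions $2$ and $3$, the only simply connected closed manifolds are the
spheres, and $A^1=0$ forces $A$ to be the cohomology ring. The conjecture is
known there. For $S^2$ it is part of Theorem~\ref{known}. For $S^3$ it follows
from the formality of $F(S^3,n)\cong S^3\times F(\R^3,n-1)$, a property which
descends to $\Q$; see~\cite{I1}. We thus obtain:

\begin{corollary}
\label{cor}
The Lambrechts--Stanley conjecture holds for every simply connected closed
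topological manifold $M$. The rational homotopy type of $F(M,n)$ depends only
on $n$ and on the rational homotopy type of $M$.
\end{corollary}

The next construction is that of~\cite[Definition~5]{BMP}, with a differential
allowed on $A$.

\begin{definition}
\label{def:punct}
Let $\oA:=A/A^m$, and let $\mathring\Delta$ be the image of $\Delta$ in
$\oA\ot\oA$. The {\em punctured model\/} is
$E_n(\oA):=E_n(\oA,\mathring\Delta)$.
\end{definition}

\begin{theorem}
\label{thm:punct}
Let $M$ and $A$ be as in Theorem~\ref{main}. Then $E_n(\oA)$ is a rational
model of $F(M\setminus{\rm pt},n)$. More generally, if $q\subset M$ has $r$
elements, then $\Q\ot_{E_r(A)}E_{r+n}(A)$ is a rational model of
$F(M\setminus q,n)$.
\end{theorem}

Theorem~7 of~\cite{BMP} is the first assertion for a simply connected algebraic
variety, with $A$ its cohomology ring and with complex coefficients. The
hypothesis on $H^1$ in Theorem~\ref{main} is needed:

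\begin{proposition}
\label{sharp}
There is a closed orientable smooth $4$-manifold $M$ with $b_1(M)=1$, whose
cohomology ring $H$ is a Poincar\'e duality model of $M$, such that $E_2(H)$ is
not a model of $F(M,2)$.
\end{proposition}

Our proof of Theorem~\ref{main} uses the algebras of labelled graphs
of~\cite{CW,I1}, which go back to Kontsevich~\cite{Kon}; see also~\cite{LV}. We
recall them in Section~\ref{sec:graphs}. What replaces the integrals is a
quotient algebra of {\em local graphs\/}, whose labels are germs of forms along
diagonals (Section~\ref{sec:local}). Any suitably normalized augmentation of
the algebra of local graphs yields a model of the configuration spaces. In
Section~\ref{sec:points} we construct one by obstruction theory. The only
possible obstructions come from polygons, and we remove them by pushing the
Thom class off the diagonal along a topological Morse function
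(Proposition~\ref{polygon}).

Several ingredients have precedents. Obstruction theory was used in place of
integrals in~\cite{W2}, in an operadic setting. Polygons also obstruct the
intrinsic formality of the little disks operads~\cite{FW}, where they are
removed by a reflection. Cochains supported near diagonals were used by
Johnson-Freyd~\cite{JF} to study Frobenius structures. The reduction to
trivalent graphs and the degree count in Lemma~\ref{homology} follow
\cite{W1,CW,I1}. We make no claim about the action of the little disks operad,
nor about integral homotopy types.

\section{\bf Examples and first applications}
\label{sec:ex}

Throughout the paper, $S^+:=S\sqcup\{0\}$. We will often use the inductive form
of the standard basis of the $E$-models; see~\cite[Proposition~2.1]{Bez}, and
\cite{LS2} for both parities of $m$.

\begin{proposition}[Bezrukavnikov~\cite{Bez}]
\label{bez}
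Write $E_S=E_S(A,\nabla)$. As a graded $E_S$-module,
\[
E_{S^+}=(E_S\ot A)\oplus\bigoplus_{i\in S}G_{i0}\,E_S .
\]
The first summand is a subcomplex, and the quotient is a direct sum of $|S|$
shifted copies of $E_S$.
\end{proposition}

\begin{example}
Let $M$ and $A$ be as in Theorem~\ref{main}, with $m$ even. The small model
$J_n(A):=E_n(A)/(G_{i1},\Delta_{i1};\ i\ge2)$ of~\cite{BMP} is then a rational
model of $F(M,n)$. Indeed, give $A^j$ weight $j$ and $G_{ij}$ weight $m$. The
differential of $A$ raises the weight, and the rest of the differential
preserves it. On the associated graded algebras, $E_n(A)\to J_n(A)$ is the
quasi-isomorphism of~\cite[Theorem~4]{BMP} for the Poincar\'e duality algebra
underlying $A$.
\end{example}

\begin{example}
A simply connected closed $4$-manifold is formal. Hence the rational homotopy
types of its configuration spaces depend only on its intersection form over
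$\Q$. For instance, Freedman's non-smoothable $E_8$-manifold and the connected
sum of eight copies of $\C{\mathbb P}^2$ have rationally equivalent
configuration spaces.
\end{example}

The computation that follows is independent of the rest of the paper. It is
modelled on the equivariant propagators of Lescop~\cite{Les} in dimension $3$.
One-loop terms for non-simply connected manifolds also appear in~\cite{NW}.

\begin{proof}[Proof of Proposition~\ref{sharp}]
Let $N=T^3$, and choose $\varphi\in SL_3(\Z)$ with $\det(1-\varphi)\ne0$, for
example the companion matrix of $t^3-t-1$. Let $M$ be the mapping torus
$N\times\R/(q,\tau)\sim(\varphi q,\tau+1)$. By the Wang sequence,
$H=\Lambda(a,s)$ with $|a|=1$ and $|s|=3$. This algebra is free, so it is a
model of $M$. Put $\alpha=a_1-a_2$ and $\beta=s_1-s_2$. Then
$\Delta=\pm\alpha\beta$, and $E_2(H)$ maps quasi-isomorphically onto
\[
B_0:=(H\ot H)/(\Delta)\cong H\ot\Lambda(\alpha,\beta)/(\alpha\beta).
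\]

Let $K$ be the fraction field of $\Q[[x,y]]$. For a DGA $B$, a $1$-cocycle $b$
and $u\in\{x,y,x+y\}$, put $H_u:=H^*(B[[x,y]],d+ub)\ot K$. The product
$H_x\ot H_y\to H_{x+y}$ depends only on the quasi-isomorphism type of $B$ and on
the class of $b$. For $B_0$ this product vanishes for every $b\ne0$: if $b$ is a
multiple of $\alpha$ then $H_u=H\beta\ot K$, and otherwise $H_u=0$. We show that
it does not vanish for $B=\Omega(F(M,2))$ and $b=\alpha$.

Here $H_u$ is the cohomology of $F(M,2)$ with coefficients in
${\mathbb L}\boxtimes{\mathbb L}^{-1}$, where ${\mathbb L}$ is the rank one
$K$-local system pulled back from $S^1$ with monodromy $e^{\pm u}$. The Wang
sequence gives $H^*(M;{\mathbb L})=0$, and the coefficients are trivial near the
diagonal. So the residue $H_u^j\to H^{j-3}(M;K)$ is an isomorphism. It is
computed by integration over the fibres of the sphere bundle $p:P\to M$
surrounding the diagonal. Let $g_u\in H^3_u$ have residue $1$.

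The vector field $\partial/\partial\tau$ gives a section $z$ of $p$. Let
$g\in H^3(P;\Q)$ have fibre integral $1$ and satisfy $z^*g=0$. Then
$g_u|_P=g+p^*c_u$, where $c_u=z^*g_u\in H^3(M;K)$. Since $g^2=0$ and
$c_xc_y=0$, the residue of $g_xg_y$ is $\pm(c_x-c_y)$.

To compute $c_u$, pull $g_u$ back along $(q,q',\tau)\mapsto([q,0],[q',\tau])$.
This map is transverse to the diagonal. Let
$\gamma_+,\gamma_-\in H^3(N\times N;K)$ be the restrictions to slices with
$0<\tau<1$ and $-1<\tau<0$. The residue condition gives
$\gamma_+-\gamma_-=\pm[\Delta_N]$. Periodicity gives
$\gamma_-=t\,(1\times\varphi)^*\gamma_+$, with $t=e^{\pm u}$. Therefore
\[
\langle c_u,N\rangle=\langle\gamma_+,\Delta_N\rangle
=\pm\big\langle(1-t(1\times\varphi)^*)^{-1}[\Delta_N],\Delta_N\big\rangle .
\]
This is a rational function of $t$. Its derivative at $t=0$ is, up to sign, the
Lefschetz number $\det(1-\varphi)\ne0$. So it is not constant, $c_x\ne c_y$, and
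$g_xg_y\neq0$.
\end{proof}

\section{\bf Algebras of labelled graphs}
\label{sec:graphs}

From now on, $M$ is a closed connected oriented topological manifold of
dimension $m\ge4$, $A$ is a Poincar\'e duality model of $M$, and
$H:=H^*(M;\Q)$. The hypothesis $H^1=0$ enters only through
Lemma~\ref{homology}(iii) and in Section~\ref{sec:punct}.

\subsection{The construction}
\label{ss:constr}
A {\em labelling\/} is a functor $\sL$ from finite sets, with all maps, to
DGA's, with $\sL(\emptyset)=\Q$, together with a symmetric cocycle
$\nabla\in\sL(\{1,2\})$ of degree $m$. For finite sets $S$ and $I$, consider
products
\[
\prod_{v\in I}\xi_v\cdot\Gamma\cdot f .
\]
Here the $\xi_v$ are symbols of degree $-m$, $\Gamma$ is a monomial in symbols
$G_{vw}=(-1)^mG_{wv}$ of degree $m-1$, indexed by $v\ne w$ in $S\sqcup I$, and
$f\in\sL(S\sqcup I)$. All factors commute in the graded sense. We view $\Gamma$
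as a graph with {\em external\/} vertices $S$, {\em internal\/} vertices $I$
and {\em label\/} $f$.

Let $\GG_\sL(S)$ be the span of these products, for all $I$, modulo renaming of
the internal vertices. It is a graded commutative algebra: to multiply two
graphs, one takes their sets of internal vertices to be disjoint. Its
differential is
\[
d=d_0+d_c-\partial .
\]
The term $d_0$ differentiates the label. The term $d_c$ {\em cuts\/} an edge, by
the rule $G_{vw}\mapsto\nabla_{vw}$. The term $\partial$ is the sum, over all
edges with an internal endpoint $v$, of the {\em contractions\/}
\begin{equation}
\label{contr}
\xi_vG_{wv}\cdot x\longmapsto x|_{v=w}.
\end{equation}
If $w$ is internal too, the choice of $v$ does not matter, because
$\xi_vG_{wv}\xi_w=\xi_wG_{vw}\xi_v$.

For even $m$, multiple edges vanish, so~(\ref{contr}) never creates a loop. For
odd $m$ we set $G_{ww}=0$. This is compatible with $d_c$, since symmetry gives
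$\nabla_{ww}=0$. The elements $\xi_vG_{wv}$ have degree $-1$, so two
contractions anticommute with each other and with $d_0+d_c$. Hence $d^2=0$, and
$\GG_\sL$ is an FI-DGA.

Let $\phi:\sL\to\sL'$ be a natural map, and suppose that
$\phi\nabla=\nabla'+d\eta$ with $\eta$ symmetric (that is, multiplied by
$(-1)^m$ under the flip). Then $\phi$ and the {\em translation\/}
\begin{equation}
\label{transl}
G_{vw}\longmapsto G_{vw}+\eta_{vw}
\end{equation}
define a map of FI-DGA's $\GG_\sL\to\GG_{\sL'}$. It commutes with $\partial$
because it commutes with the derivatives $\partial/\partial G_{vw}$, and
$\eta_{ww}=0$ for odd $m$.

\subsection{Adding a point}
For $x\in\GG_\sL(S^+)$, let $x^v$ be obtained from $x$ by giving the vertex $0$
a new name $v$. Define operators on $\GG_\sL(S^+)$, in which $v$ becomes an
internal vertex, by
\[
h_0x:=\xi_vG_{0v}\,x^v,\qquad T_0x:=\xi_v\nabla_{v0}\,x^v .
\]
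They are linear over $\GG_\sL(\emptyset)$, and the vertex $0$ is isolated in
$T_0x$. Cutting the new edge of $h_0x$ gives $T_0x$, and contracting it gives
$x$. The remaining terms of $dh_0x$ form $-h_0dx$, except for the contractions
of edges joining $v$ to a vertex $i\in S$, which were not allowed in $x$. Hence
\begin{equation}
\label{stokes}
dh_0+h_0d=T_0-1+\sum_{i\in S}G_{i0}\,r_i,
\end{equation}
for certain linear maps $r_i:\GG_\sL(S^+)\to\GG_\sL(S)$.

Choose quasi-isomorphisms $A\stackrel\rho\leftarrow R\to\Omega(M)$ with $\rho$
surjective, and identify $H^*(R)$ with $H$. Rescaling $\int$ only rescales the
generators $G_{ij}$ of $E_S(A)$, so we may assume that $\int\rho$ induces
evaluation on the fundamental class. Lift $\Delta$ to a symmetric cocycle
$\nabla\in R\ot R$. For the labelling $V\mapsto R^{\ot V}$ we write
\[
\GG(S):=\GG_\sL(S),\qquad \VV:=\GG(\emptyset).
\]
The algebra $\VV$ is free on the connected graphs. The $\VV$-module $\GG(S)$ is
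semifree, as one sees by filtering it by the number of edges in the components
that meet $S$. For a DGA map $\kappa:\VV\to Q$, define the FI-DGA
\[
Y_\kappa(S):=\GG(S)\ot_\VV Q ,
\]
and consider the subcomplex
\[
N_\kappa(S^+):=(Y_\kappa(S)\ot R)\oplus\bigoplus_{i\in S}G_{i0}\,Y_\kappa(S)
\ \subset\ Y_\kappa(S^+).
\]

\begin{lemma}
\label{criterion}
Let $\psi:Y_\kappa(S^+)\to X$ be a chain map. If its restriction to
$N_\kappa(S^+)$ is a quasi-isomorphism, then so is $\psi$.
\end{lemma}

\begin{proof}
By~(\ref{stokes}), every cocycle of $Y_\kappa(S^+)$ is cohomologous to one in
$N_\kappa(S^+)$. So the inclusion is surjective in cohomology, and by hypothesis
it is injective.
\end{proof}

\subsection{Comparison with the $E$-model}
Define an algebra map $\pi:\GG(S)\to E_S(A)$ as follows. It kills every graph in
which some internal vertex meets an edge. It sends an isolated internal vertex
$\xi_va_v$ to $\int\rho a$. It applies $\rho$ to the labels of the external
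vertices, and sends $G_{ij}$ to $G_{ij}$. For $S=\emptyset$ we call this map
$\eps:\VV\to\Q$.

By~(\ref{diag}), if $v$ is a univalent internal vertex with label $a$, then
\begin{equation}
\label{leaf}
\pi(\xi_v\nabla_{vw}a_v)=(\rho a)_w .
\end{equation}
In words: cutting the edge at $v$ and then integrating the label of $v$ has the
same effect as contracting that edge. The next result is proved over $\R$
in~\cite{I1}. We include a short proof.

\begin{proposition}
\label{toE}
The map $\pi$ commutes with the differentials, and induces a quasi-isomorphism
of FI-DGA's $Y_\eps(S)\to E_S(A)$.
\end{proposition}

\begin{proof}
It suffices to check $\pi d\Gamma=0$ when the internal vertices of $\Gamma$ span
a nonempty connected subgraph and every edge meets one of them. A term of
$d\Gamma$ survives only if all its internal vertices are isolated. This leaves
three cases.

If $\Gamma$ is an isolated vertex, use $\int d=0$. If $\Gamma$ has a single
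edge, the cut cancels the contraction, by~(\ref{leaf}). Otherwise $\Gamma$ has
one internal vertex $v$, of valence at least $2$, and only contractions
contribute. By the last relation in~(\ref{arnold}), the label of $v$ factors
out of their sum. A direct check shows that each contraction $v\to i$, followed
by $\pi$, respects the first two relations in~(\ref{arnold}) for edges at $v$.
Using them repeatedly, we rewrite the product of the edges as
$\sum_ic_iG_{iv}$, where the $c_i$ are polynomials in the $G_{jk}$,
$j,k\in S$, and $\sum_ic_i=0$. The sum of the contractions is then
$\pm\sum_ic_i=0$.

The induced map is an isomorphism for $S=\emptyset$. If it is a
quasi-isomorphism for $S$, then so is $N_\eps(S^+)\to E_{S^+}(A)$, by
Proposition~\ref{bez} and the five lemma. Lemma~\ref{criterion} completes the
induction.
\end{proof}

\section{\bf Local graphs}
\label{sec:local}

\subsection{Germs of forms}
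For a subset $Z$ of a manifold $X$, let $\Omega(X;Z)$ be the quotient of
$\Omega(X)$ by the forms that {\em vanish near $Z$\/}, that is, vanish on some
neighbourhood of each point of $Z$. Polynomial forms extend from simplicial
subsets. So $\Omega(X;Z)$ is the filtered colimit, over the families
${\mathcal U}$ of open sets covering $Z$, of the forms on the
${\mathcal U}$-small simplices. Its cohomology is therefore
$\varinjlim_{U\supset Z}H^*(U)$. This equals $H^*(Z)$ when $Z$ is locally
compact and locally contractible.

Choose a symmetric cocycle $\theta\in\Omega^m(M\times M)$ which vanishes on
$F(M,2)$ and represents the Thom class of the diagonal. Its class in $H\ot H$
satisfies~(\ref{diag}), for the right choice of sign, and so equals the class of
$\nabla$. Hence $\nabla=\theta+d\eta$ in $\Omega(M\times M)$, with $\eta$
symmetric.

We abbreviate $F_S:=F(M,S)$. The pair $(F_S\times M,F_{S^+})$ is a locally
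trivial bundle pair over $F_S$~\cite{FN}, whose fibre is $M$ modulo the
complement of $|S|$ points. By the Leray--Hirsch theorem,
\begin{equation}
\label{LH}
H^*(F_S\times M,F_{S^+})\mbox{ is free over $H^*(F_S)$ on the classes }
\theta_{i0},\ i\in S.
\end{equation}

\subsection{The local algebra}
Consider the labelling $V\mapsto\Omega(M^V)$, with the cocycle $\theta$. To a
graph $\Gamma$ on $S\sqcup I$ attach the submanifold
\[
Z_\Gamma:=\{x\in F_S\times M^I;\ x_v=x_w\mbox{ for every edge $vw$ of }\Gamma\}
\subset M^{S\sqcup I}.
\]
The graphs whose label vanishes near $Z_\Gamma$ span a differential ideal. This
is clear for products, for $d_0$ and for contractions. For the cut of an edge
$vw$, note that a point of $Z_{\Gamma\setminus vw}$ either lies in $Z_\Gamma$,
or has $x_v\ne x_w$, in which case $\theta_{vw}$ vanishes near it.

\begin{definition}
The algebra of {\em local graphs\/} $\LL(S)$ is the quotient by this ideal. Thus
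the label of $\Gamma$ lies in $\Omega(M^{S\sqcup I};Z_\Gamma)$. We put
$\LL:=\LL(\emptyset)$.
\end{definition}

A graph that connects two external vertices is zero in $\LL(S)$. There are maps
of FI-DGA's
\[
\GG(S)\longrightarrow\LL(S)\longleftarrow\Omega(F_S).
\]
The first is the translation~(\ref{transl}) by $\eta$. The second views a form
as the label of the graph with no edges and no internal vertices.

A {\em point\/} of a DGA $B$ is a DGA map $\kappa:B\to Q$ with $H^*(Q)=\Q$. We
may always factor $\kappa$ through a DGA which is obtained from $B$ by
successively adjoining free generators and maps quasi-isomorphically to $Q$. So
we may assume that $Q$ is a semifree $B$-module. If $B\to B'$ is a
quasi-isomorphism, then $B'\to B'\ot_BQ$ is a point of $B'$. A point of $\VV$ or
$\LL$ is {\em normalized\/} if it sends the class of a single vertex
$\xi_va_v$, for a cocycle $a$, to $\langle a,[M]\rangle$.

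\begin{proposition}
\label{local}
Let $\kappa:\LL\to Q$ be a normalized point with $Q$ semifree over $\LL$, and
put $X(S):=\LL(S)\ot_\LL Q$. Then both maps
\[
Y_\kappa(S)\longrightarrow X(S)\longleftarrow\Omega(F_S)
\]
are quasi-isomorphisms.
\end{proposition}

\begin{proof}
We begin with the right-hand map. Let $\LL_0(S)\subset\LL(S)$ be spanned by the
graphs whose external vertices are all isolated, and put
$X_0(S):=\LL_0(S)\ot_\LL Q$. Filtering by the number of edges and using the
K\"unneth formula, we see that $\Omega(F_S)\ot\LL\to\LL_0(S)$ is a
quasi-isomorphism. Hence so is $\Omega(F_S)\to X_0(S)$.

For $j\in S$, define $h_j$ and $T_j$ like $h_0$ and $T_0$. The operator $h_j$ is
well defined on $\LL(S)$, since $Z_{h_j\Gamma}$ projects into $Z_\Gamma$. The
last sum in~(\ref{stokes}) vanishes in $\LL(S)$. So $T_j$ is an $\LL$-linear
chain map homotopic to the identity. It makes $j$ isolated and keeps other
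isolated external vertices isolated. The composite $T$ of all the $T_j$
therefore maps $X(S)$ to $X_0(S)$, and is homotopic to the identity of $X(S)$.

It remains to see that each $T_j$ acts as the identity on $H^*(X_0(S))$. Let
$x\in\Omega(F_S)$ be a cocycle, so that $T_jx=\xi_v\theta_{vj}x^v$. The forms
$x^v$ and $x$ define cocycles in $\Omega(M^S\times M;Z)$, where
$Z=\{x_v=x_j\}\subset F_S\times M$. They agree on $Z$, so they are cohomologous.
Multiplication by $\theta_{vj}$ is a chain map from this complex to
$\Omega(M^S\times M;F_S\times M)$. Hence $T_jx$ is cohomologous to
$\xi_v\theta_{vj}\,x$. By~(\ref{diag}) and the normalization of $\kappa$, the
class of $\xi_v\theta_{vj}$ is $1$. Thus $X_0(S)\to X(S)$ is a
quasi-isomorphism.

For the left-hand map we argue by induction, the case $S=\emptyset$ being
trivial. Consider the square
\[
\begin{array}{ccc}
Y_\kappa(S)\ot R&\longrightarrow&N_\kappa(S^+)\\
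\downarrow&&\downarrow\\
X(S)\ot R&\longrightarrow&X(S^+).
\end{array}
\]
Its left arrow is a quasi-isomorphism, by induction. The cohomology of the cone
of the top arrow is free over $H^*(Y_\kappa(S))$ on the classes of the pairs
$(\nabla_{i0},G_{i0})$. By the first part of the proof, the cohomology of the
cone of the bottom arrow is the module~(\ref{LH}). Since $G_{i0}=0$ in
$\LL(S^+)$, the pair $(\nabla_{i0},G_{i0})$ is sent to
$(\theta_{i0}+d\eta_{i0},\eta_{i0})$, which is cohomologous to
$(\theta_{i0},0)$. So the cones are quasi-isomorphic, and the right arrow is a
quasi-isomorphism. Now apply Lemma~\ref{criterion}.
\end{proof}

\section{\bf Existence and uniqueness of points}
\label{sec:points}

We will show that $\LL$ has a normalized point, and that for $H^1=0$ all
normalized points of $\VV$ give the same model.

\subsection{The obstruction complexes}
\label{ss:obs}
Filter $\VV$ and $\LL$ by the number of edges, called the {\em weight\/}. For a
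filtered DGA $B$, let $(\bE_1(B),d_1)$ be the first term of its spectral
sequence. Write $\VV=\Sym(\bW)$, where $\bW=\bigoplus_{p\ge0}\bW_p$ is spanned
by the connected graphs. By the K\"unneth formula,
\[
\bE_1(\VV)=\Sym(W),\qquad \bE_1(\LL)=\Sym(W').
\]
Here $W=H^*(\bW,d_0)$ is spanned by connected graphs with a label in $H$ at each
vertex. The space $W'$ is spanned by connected graphs with a single label in
$H$, because $Z_\Gamma\cong M$ for connected $\Gamma$.

In both cases the weight zero part is $W_0=\xi H$. Let $\eps_0:\Sym(W_0)\to\Q$
be evaluation on the fundamental class. Normalized points are those which
induce $\eps_0$. By~(\ref{leaf}),
\begin{equation}
\label{weightone}
\eps_0d_1=0\mbox{ on $W_1$ and on $W'_1$.}
\end{equation}
For $p\ge2$, define $\delta:W_p\to W_{p-1}$ by taking the component of $d_1$ in
$\Sym(W_0)\ot W_{p-1}$ and applying $\eps_0$. This makes $W_{\ge1}$ a complex.
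The same applies to $W'$.

The {\em genus\/} of a connected graph with $e$ edges and $k$ vertices is
$g=e-k+1$. If its label has degree $j$, then its degree is
\begin{equation}
\label{degree}
j+(m-1)e-mk=j+m(g-1)-e .
\end{equation}
A {\em leaf\/} is a univalent vertex. A {\em polygon\/} is a connected graph all
of whose vertices are bivalent.

\begin{lemma}
\label{homology}
\begin{itemize}
\item[(i)] The subcomplex of trees in $W'$ is exact in weights $\ge2$.
\item[(ii)] The quotient of $W'$ by the trees and the polygons has no
cohomology in negative degrees.
\item[(iii)] If $H^1=0$, then $W$ has no cohomology of degree $0$ in weights
$\ge2$.
\end{itemize}
\end{lemma}

\begin{proof}
By~(\ref{leaf}), the cut and the contraction of an edge at a leaf cancel in
$\delta$. Cutting any other separating edge does not contribute to $\delta$.
So $\delta$ is the sum of the cuts of non-separating edges and of $-\partial'$,
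where $\partial'$ contracts the edges that do not meet a leaf. The cuts lower
the genus, and each weight contains only finitely many genera. It is therefore
enough to prove the three statements for $\partial'$. This operator preserves
the genus and the number of leaves, and it vanishes in weight $2$.

For a leaf $v$ in a graph of weight at least $2$, subdivide its edge by the rule
\[
\xi_vG_{wv}\,x\longmapsto\xi_uG_{wu}\,\xi_vG_{uv}\,x ,
\]
where $u$ is a new vertex with label $1$. Let $h$ be the sum of these operations
over all leaves. Contracting the edge $wu$ gives back the graph, and the other
contractions anticommute with $h$. So $\partial'h+h\partial'$ is multiplication
by the number of leaves. Thus the graphs with leaves form an acyclic summand in
weights $\ge2$. This proves~(i).

Now consider graphs without leaves. For even $m$, allow loops as well. Since
multiple edges vanish, $\partial'$ preserves the number of loops, and our
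complex is a direct summand of the larger one. For odd $m$, graphs with loops
are zero. Call a vertex {\em essential\/} if its valence is at least $3$ or, in
the case of $W$, if its label has positive degree. Filter by the number of
essential vertices.

A graph with an essential vertex arises from a {\em core\/}, in which all
vertices are essential, by replacing each edge $ww'$ with a string
\[
s_b=(\xi_{u_1}G_{wu_1})(\xi_{u_2}G_{u_1u_2})\cdots
(\xi_{u_b}G_{u_{b-1}u_b})\,G_{u_bw'},\qquad s_0=G_{ww'} .
\]
For $b\ge1$, the $b+1$ contractions of $s_b$ give $s_{b-1}$ with alternating
signs. The complex of strings therefore has one-dimensional cohomology, spanned
by $s_0$. The part of the associated graded complex with a given core is a
tensor product of string complexes, modulo the finite automorphism group of the
core. Hence the cohomology is a subquotient of the span of the cores and of the
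polygons without essential vertices. In $W$, the latter have degree $-e<0$.

In a core with $b$ bivalent vertices, counting half-edges gives
$e\le3(g-1)+b$. By~(\ref{degree}), its degree is at least
\[
j-b+(m-3)(g-1).
\]
In $W'$ we have $b=0$ and $g\ge2$, which proves~(ii). In $W$, if $H^1=0$, we
have $j\ge2b$. Either $g\ge2$, or $g=1$ and $b\ge1$. Since $m\ge4$, the degree
is positive in both cases. This proves~(iii).
\end{proof}

\subsection{Extending points}
In the next lemma, filtrations are increasing, exhaustive and multiplicative,
and start in weight $0$. We assume $H^*(F_0B)=\Sym(W_0)$, and call a point
normalized if it induces $\eps_0$ there.

\begin{lemma}
\label{extend}
Let $\phi:B\to B'$ be a map of filtered DGA's. Suppose that
$\bE_1(B')=\bE_1(B)\ot\Sym(U)$, where $U=\bigoplus_{p\ge1}U_p$. Define
$\delta:U_p\to U_{p-1}$ as in \S\ref{ss:obs}. Assume that $\eps_0d_1=0$ on
$U_1$, and that $(U,\delta)$ has no cohomology of degree $-1$ in weights
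$\ge2$. If $B$ has a normalized point, then so does $B'$.
\end{lemma}

\begin{proof}
We first extend $\phi$ to a filtered DGA $\tilde B=B\ot\Sym(U)$, with
$dU_p\subset F_{p-1}\tilde B$, so that it induces the given isomorphism on
$\bE_1$. Suppose this is done on $\tilde B_{<p}:=B\ot\Sym(U_{<p})$. Then $\phi$
is a quasi-isomorphism on $F_{p-1}$. Represent a basis element $u\in U_p$ by
$b\in F_pB'$ with $db\in F_{p-1}B'$. We can write $db=\phi(z)+db'$, with
$z\in F_{p-1}\tilde B_{<p}$ a cocycle and $b'\in F_{p-1}B'$. Put $du:=z$ and
$\phi(u):=b-b'$. The resulting map $\tilde B\to B'$ is a quasi-isomorphism, so
it suffices to extend a normalized point $\kappa:B\to Q$ to $\tilde B$.

For $u\in U_p$ with $p\ge2$ we have
\begin{equation}
\label{du}
du=\sum_ib_iu_i+r,\qquad b_i\in F_0B,\quad r\in\tilde B_{<p-1},
\end{equation}
where the $u_i$ form a basis of $U_{p-1}$. The $b_i$ are cocycles, and
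$\delta u=\sum_i[\kappa b_i]u_i$.

Suppose $\kappa$ is defined on $\tilde B_{<p}$. For $u\in U_p$, let
$o(u)\in H^*(Q)=\Q$ be the class of $\kappa(du)$. It can be nonzero only in
degree $-1$, and $\kappa$ extends over $U_p$ if $o=0$. For $p=1$ we have
$o=\eps_0d_1=0$.

Let $p\ge2$. Differentiate~(\ref{du}) for an element of $U_{p+1}$ and apply
$\kappa$. This gives $o\delta=0$. By hypothesis, $o=\lambda\delta$ for some
linear form $\lambda$ on the degree zero part of $U_{p-1}$. Replace $\kappa$ by
$\kappa-\lambda$ on $U_{p-1}$. This is still a DGA map on $\tilde B_{<p}$, and
now $o=0$, by~(\ref{du}). The values on each $U_p$ are changed at most once, so
the process converges.
\end{proof}

\subsection{Polygons}
Let $\FF\subset\LL$ be the sub-DGA of forests. Let $C\subset\LL$ be spanned by
the polygons, with the differential $d_0-\partial$. Then $C\oplus\FF$ is a
subcomplex of $\LL$, and cutting an edge is a chain map $d_c:C\to\FF$ of degree
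one. By~(\ref{degree}), a polygon with $k$ vertices and a label of degree $k-1$
has degree $-1$. These classes are not covered by Lemma~\ref{homology}, and they
require a geometric argument.

\begin{lemma}
\label{flow}
There are a homotopy $f_t:M\to M$, $0\le t\le1$, with $f_0={\rm id}$, and a
finite disjoint union of closed balls $D\subset M$, such that:
\begin{itemize}
\item[(a)] if $x_{i+1}=f_{t_i}(x_i)$ for all $i\in\Z/k$, then all the $x_i$ are
equal;
\item[(b)] every fixed point of $f_1$ lies in $D$.
\end{itemize}
\end{lemma}

\begin{proof}
We first find $D$, a finite set $P$ in its interior, and a continuous function
$\mu:M\setminus P\to\R$ which is the first coordinate of a chart near every
point outside the interior of $D$.

For $m\ge5$, the manifold $M$ has a handle decomposition, by
\cite[Essay~III]{KS} for $m\ge6$ and~\cite{Quinn} for $m=5$;
see~\cite[Theorem~9.1]{FQ}. This gives a topological Morse function $\mu$, as
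in~\cite[Essay~III, \S3]{KS}. We take for $P$ its critical points, and for $D$
small balls around them. For $m=4$, the complement of a point has a smooth
structure~\cite[Theorem~8.2]{FQ}. Let $\mu$ be a Morse function on it. Outside a
small ball around the puncture it has finitely many critical points, which we
enclose in further balls.

By compactness, there are finitely many isotopies $g^1_t,\dots,g^l_t$ of $M$
with the following properties. Each starts at the identity and is compactly
supported in one of these charts of $M\setminus P$. Each moves points only in
the direction of increasing first coordinate. Every point outside $D$ is moved
by some $g^i_1$. Put $f_t:=g^l_t\cdots g^1_t$. Then $f_t$ fixes $P$. Elsewhere
$\mu(f_tx)\ge\mu(x)$, with equality only if every $g^i_t$ fixes $x$. Both (a)
and (b) follow.
\end{proof}

\begin{proposition}
\label{polygon}
The map $d_c:H^{-1}(C)\to H^0(\FF)$ is zero.
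\end{proposition}

\begin{proof}
The set $\Sigma:=\{(x,f_tx);\ x\in M,\ 0\le t\le1\}$ is closed in $M\times M$
and contains the diagonal. Let $\vartheta\in\Omega^m(M\times M)$ be a cocycle
which vanishes on the complement of $\Sigma$, not necessarily symmetric. We
define a complex $\DD(\vartheta)=\vec C\oplus\vec\FF$ by repeating the
construction of $C\oplus\FF$, with two changes.

First, the edges are directed: $G_{vw}$ and $G_{wv}$ are now independent
symbols. The space $\vec C$ is spanned by the coherently directed polygons with
at least two vertices, and $\vec\FF$ by the disjoint unions of directed paths.
Second, the label of $\Gamma$ lies in $\Omega(M^I;Z^\Sigma_\Gamma)$, where
\[
Z^\Sigma_\Gamma:=\{x\in M^I;\ (x_v,x_w)\in\Sigma
\mbox{ for every edge $G_{vw}$ of }\Gamma\}.
\]
Cuts are given by $G_{vw}\mapsto\vartheta_{vw}$ and contractions
by~(\ref{contr}). They are well defined for the same reasons as in $\LL$.

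No symmetry is needed for this to be a complex. Indeed, if loops $G_{vv}$ are
allowed, then contractions anticommute with cuts, and commute with arbitrary
translations. But the two contractions of $\xi_1\xi_2G_{12}G_{21}f$ give
$(-1)^m$ and $(-1)^{m-1}$ times the same labelled loop. So they cancel, and
loops never occur.

Forgetting the directions and restricting the germs gives a chain map
$\DD(\theta)\to C\oplus\FF$. By Lemma~\ref{flow}(a), for a directed polygon the
set $Z^\Sigma_\Gamma$ is just the diagonal $Z_\Gamma$. Hence $C$ is the complex
of coinvariants of $\vec C$ under the involution $G_{vw}\mapsto(-1)^mG_{wv}$,
and $H^*(\vec C)\to H^*(C)$ is onto. It therefore suffices to show that the
connecting map $H^{-1}(\vec C)\to H^0(\vec\FF)$ of $\DD(\theta)$ vanishes.

Let $\theta':=(f_1\times{\rm id})^*\theta$. This cocycle vanishes off the graph
of $f_1$. The maps $f_t\times{\rm id}$ send the complement of $\Sigma$ into
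$F(M,2)$. So $\theta=\theta'+d\eta'$, where $\eta'$ vanishes off $\Sigma$. The
translation by $\eta'$ is an isomorphism $\DD(\theta)\to\DD(\theta')$ which
preserves $\vec\FF$ and induces the identity on $\vec C$. We may thus replace
$\theta$ by $\theta'$.

Cut an edge $G_{vw}$ of a directed polygon $\Gamma$ with label $f$. The result
is a path with label $\pm\theta'_{vw}f$. Let $x\in Z^\Sigma_{\Gamma\setminus vw}$.
If $x_w\ne f_1(x_v)$, then $\theta'_{vw}$ vanishes near $x$. If $x_w=f_1(x_v)$,
then Lemma~\ref{flow} shows that $x=(z,\dots,z)$ with $z\in D$. Hence the cut is
zero whenever $f$ vanishes near the diagonal copy of $D$ in $M^I$.

The connecting map therefore factors through the cohomology of the quotient of
$\vec C$ in which the labels lie in $\Omega(M^I;D)$. These labels have
cohomology only in degree $0$. Filtering by the number $k\ge2$ of vertices, we
see that the quotient has cohomology only in the degrees $-k\le-2$.
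\end{proof}

\begin{proposition}
\label{exist}
The algebra $\LL$ has a normalized point.
\end{proposition}

\begin{proof}
Choosing representing cocycles gives a map $\Sym(W_0)\to\FF$. Apply
Lemma~\ref{extend} to it, with $U$ spanned by the trees of positive weight. The
hypotheses hold by~(\ref{weightone}) and Lemma~\ref{homology}(i). We get a
normalized point $\kappa:\FF\to Q$.

Let $B:=\FF\ot\Sym(C)$, with the differential inherited from the complex
$C\oplus\FF$. An extension of $\kappa$ to $B$ is the same as a null-homotopy of
the chain map $\kappa d_c:C\to Q$. Since $H^*(Q)=\Q$, this map is zero in
cohomology, by Proposition~\ref{polygon}. So the extension exists.

Finally, apply Lemma~\ref{extend} to the multiplication map $B\to\LL$. Now $U$
is spanned by the connected graphs other than trees and polygons. We have
$U_1=0$, and Lemma~\ref{homology}(ii) gives the remaining hypothesis.
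\end{proof}

\subsection{Uniqueness}

\begin{proposition}
\label{unique}
If $H^1=0$, then for every normalized point $\kappa$ of $\VV$ the FI-DGA's
$Y_\kappa$ and $Y_\eps$ are weakly equivalent.
\end{proposition}

\begin{proof}
Since $\GG(S)$ is semifree over $\VV$, composing $\kappa$ with a
quasi-isomorphism does not change the weak equivalence class of $Y_\kappa$.
Neither, therefore, does a homotopy $\VV\to Q[t,dt]$. Nor does composition with
the translation by a symmetric cocycle of $R\ot R$, since this is an
automorphism of the FI-DGA $\GG$. As $\VV$ is cofibrant, $\kappa$ is homotopic
to a map with values in $\Q$. So we may assume $Q=\Q$.

A linear form $\zeta:\bW\to\Q$ of degree $-1$ extends to a derivation of $\VV$.
The derivation $[d,\zeta]$ maps $\bW_p$ to $\Q\oplus\bW_{<p}$. Hence
\[
\Phi_\zeta:=\exp(-t[d,\zeta]-dt\,\zeta)
\]
is a well-defined DGA automorphism of $\VV[t,dt]$. It gives a homotopy from
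$\kappa$ to $\kappa^\zeta:=\kappa\exp(-[d,\zeta])$.

Suppose that $\kappa=\eps$ on $\bW_{<p}$, and let $z$ be the restriction of
$\kappa-\eps$ to $\bW_p$. Then $zd_0=0$, so $z$ induces a linear form $\bar z$
on $W_p$. If $\bar z=0$, then $z=\zeta d_0$ for some $\zeta$ supported on
$\bW_p$, and $\kappa^\zeta=\eps$ on $\bW_{\le p}$. It remains to arrange
$\bar z=0$ without changing $\kappa$ on $\bW_{<p}$.

For $p=0$ we have $\bar z=0$, because $\kappa$ is normalized.

For $p=1$, the space $W_1$ is a shift of the coinvariants of the flip on
$H\ot H$. Translation by a symmetric cocycle $\gamma\in(R\ot R)^{m-1}$ fixes
$\bW_0$, and adds $\eps(\xi_1\xi_2\gamma f)$ to $\kappa(\xi_1\xi_2G_{12}f)$. By
Poincar\'e duality, every linear form of degree zero on $W_1$ arises in this
way. So a translation makes $\bar z=0$.

For $p\ge2$, apply $\kappa-\eps$ to $dw$, where $w\in\bW_{p+1}$ is a
$d_0$-cocycle. This gives $\bar z\delta=0$. By Lemma~\ref{homology}(iii),
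$\bar z=\bar\zeta\delta$ for some linear form $\bar\zeta$ on $W_{p-1}$. Lift it
to a form $\zeta$ on $\bW_{p-1}$ with $\zeta d_0=0$. Then $[d,\zeta]$ vanishes
on $\bW_{<p}$ and maps $\bW_p$ to $\Q\oplus\bW_0$, and $\kappa[d,\zeta]$ induces
$\bar\zeta\delta$ on $W_p$. Passing to $\kappa^\zeta$ therefore makes
$\bar z=0$.

The automorphisms $\Phi_\zeta$ used at step $p$ fix $\bW_{<p-1}$. So the
infinite product of those used for $p\ge2$, taken from left to right, is
eventually constant on each generator. It gives a homotopy to $\eps$ from the
point obtained after step $1$.
\end{proof}

\section{\bf Closed and punctured manifolds}
\label{sec:punct}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{exist}, there is a normalized point $\kappa:\LL\to Q$, and
we may take $Q$ semifree over $\LL$. Its restriction to $\VV$ is normalized.
Propositions~\ref{toE}, \ref{unique} and~\ref{local} give weak equivalences of
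FI-DGA's
\[
E_S(A)\stackrel\sim\longleftarrow Y_\eps(S)\ \simeq\ Y_\kappa(S)
\stackrel\sim\longrightarrow X(S)\stackrel\sim\longleftarrow\Omega(F(M,S)).
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:punct}]
Let $P$ have $r$ elements, and view $q$ as a point of $F_P$. For $S\supset P$,
let $F_S^q\cong F(M\setminus q,S\setminus P)$ be the fibre of $F_S\to F_P$ over
$q$. We claim that
\begin{equation}
\label{EM}
\Q\ot^{\mathbb L}_{\Omega(F_P)}\Omega(F_S)\longrightarrow\Omega(F^q_S)
\end{equation}
is a quasi-isomorphism. This is clear for $S=P$. By~(\ref{LH}), the cone of
$\Omega(F_S)\ot\Omega(M)\to\Omega(F_{S^+})$ is quasi-isomorphic to the free
$\Omega(F_S)$-module on the classes $\theta_{i0}$. The same holds, with the same
classes, for the restriction of the bundle to $F^q_S$. By the five lemma, the
claim passes from $S$ to $S^+$.

Now let $|S|=r+n$. Since $H^1(F_P)=0$, the map $E_P(A)\to E_S(A)$ has a relative
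Sullivan model $\Lambda V\to\Lambda V\ot\Lambda V'$, with all generators in
positive degrees. This is a cofibrant arrow. So by Theorem~\ref{main}, it also
maps by quasi-isomorphisms to the arrow $\Omega(F_P)\to\Omega(F_S)$. The algebra
$\Lambda V$ has only one augmentation. By~(\ref{EM}), the quotient $\Lambda V'$
is a model of $F^q_S$. By Proposition~\ref{bez}, $E_S(A)$ is semifree over
$E_P(A)$, so $\Lambda V'$ is also quasi-isomorphic to $\Q\ot_{E_P(A)}E_S(A)$.
This proves the second assertion.

For the first, take $P=\{*\}$ and put $K_S:=\Q\ot_AE_{P\sqcup S}(A)$. Killing
$A^m$ and the generators $G_{*i}$ defines a DGA map $K_S\to E_S(\oA)$. By
Proposition~\ref{bez},
\[
K_{S^+}=\big(K_S\ot(A\oplus\Q\,G_{*0})\big)\oplus\bigoplus_{i\in S}G_{i0}K_S .
\]
The first summand is a subcomplex, in which $dG_{*0}$ spans the line $A^m$. Thus
$A\oplus\Q\,G_{*0}\to\oA$ is a quasi-isomorphism. Comparing with the
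decomposition of $E_{S^+}(\oA)$, we conclude by induction on $|S|$ that
$K_S\to E_S(\oA)$ is a quasi-isomorphism.
\end{proof}

\end{document}
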